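\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\prob}{\mathcal{M}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}

\newenvironment{items}{\begin{list}{$\boldsymbol{\cdot}$}{\setlength{\leftmargin}{0.5cm}}}{\end{list}}

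\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{Choquet simplices of minimal analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every metrisable Choquet simplex is the simplex of all invariant probability measures of a minimal, area-preserving, real-analytic diffeomorphism of the two-torus. The area can be placed at any prescribed point of the simplex, and all of the ergodic measures can be made weakly mixing. The same holds on odd spheres and compact connected Lie groups of dimension at least two and, in the smooth category, on every closed connected manifold of dimension at least two that carries a circle action without fixed points. The proof factors the simplex approximately through the probability space over the orbits of the action, and then transports all of the orbit measures simultaneously by one diffeomorphism. As an application, we determine which $\mathrm{C}^*$-algebras are crossed products by minimal diffeomorphisms of odd spheres.
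\end{abstract}

\maketitle

\section*{Introduction}

The invariant probability measures of a homeomorphism $f$ of a compact metric space $X$ form a metrisable Choquet simplex $\prob_f(X)$. This article concerns the realisation problem for these simplices: which of them occur when $f$ is a diffeomorphism of a closed manifold? Our goals are to:
\begin{enumerate}[(I)]
\item \label{goal:smooth} realise every simplex by a minimal, volume-preserving diffeomorphism;
\item \label{goal:analytic} do so in the real-analytic category;
\item \label{goal:cstar} list the $\cs$-algebras that arise from minimal diffeomorphisms of odd spheres.
\end{enumerate}

For minimal homeomorphisms of the Cantor set there is no restriction on the simplex, by a theorem of Downarowicz \cite{Dow}. Arbitrary simplices have also been found on invariant Cantor \emph{subsets} of smooth systems. Cortez and Rivera-Letelier \cite{CRL} do this with post-critical sets of logistic maps. Recently, Lin and Tian \cite{LT} have done it for smooth diffeomorphisms in dimension at least three, prescribing the entropy function as well. In both cases the ambient system has further invariant measures. Foreman and Weiss \cite{FW1,FW2} carry Downarowicz's theorem over to the symbolic systems that model Anosov--Katok diffeomorphisms, with a view to smooth diffeomorphisms of the two-torus; we do not know of a published proof of that application.

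The difficulty in Goal~\ref{goal:smooth} is that the statistics of \emph{every} orbit must be controlled. Furstenberg \cite{Fur} showed that a minimal diffeomorphism of $\torus^2$ need not be uniquely ergodic. Using the conjugation method of Anosov and Katok \cite{AK}, Fathi and Herman \cite{FH} obtained minimal, uniquely ergodic diffeomorphisms of all closed connected manifolds with a locally free circle action. For free actions, Windsor \cite{Win} obtained minimal diffeomorphisms with a prescribed number of ergodic measures. The number of extreme points determines a simplex only when it is finite. Our first result prescribes the simplex itself, together with the position of the volume (see Theorem~\ref{thm:generic} and Example~\ref{ex:smooth}).

\begin{thm} \label{thm:a}
Let $M$ be a closed connected smooth manifold of dimension at least two. Let $R$ be a smooth circle action on $M$ without fixed points, and let $\vol$ be an $R$-invariant probability measure with smooth positive density. Let $\Delta$ be a metrisable Choquet simplex and let $z_0\in\Delta$. Then there are a minimal $C^\infty$ diffeomorphism $f$ of $M$ and an affine homeomorphism
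\[
\iota\colon\Delta\to\prob_f(M) \quad\text{with}\quad \iota(z_0)=\vol,
\]
such that every ergodic invariant measure of $f$ is weakly mixing.
\end{thm}

The dimension hypothesis is necessary, since minimal homeomorphisms of the circle are uniquely ergodic. The theorem applies to the torus and the Klein bottle, which are the only closed connected surfaces that have minimal homeomorphisms.

The strategy comes from Jacelon's work \cite{Jac} on the metric geometry of trace spaces, where this problem is not considered. In \cite[Theorem 5.3]{Jac}, the Lazar--Lindenstrauss theorem is used to intertwine an arbitrary simplex with probability spaces over spheres and balls. The benefit is that measures on a manifold can be moved by continuous transport: one passes to finitely many points, drags them along thin tubes and confines the errors to a set of small measure (see \cite[Theorem 6.4]{Jac}, which builds on \cite{JSV}). We intertwine $\Delta$ with the probability space over the orbit space of $R$. In \cite{Jac} the resulting affine maps are lifted to $^*$-homomorphisms by classification, whereas we have to lift them to diffeomorphisms. This requires a transport theorem for a whole family of measures. Theorem~\ref{thm:transport} moves all of the orbit measures of $R$ at once to approximately prescribed positions, subject only to conservation of volume. It is then used in a category argument in the style of \cite{FH}, applied to pairs $(f,\iota)$.

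Less has been known about Goal~\ref{goal:analytic}, because analytic conjugacies cannot be patched together. On odd spheres, Fayad and Katok \cite{FK} constructed uniquely ergodic analytic diffeomorphisms and Farr\'e \cite{Far} constructed weakly mixing ones. On $\torus^2$, Banerjee and Kunde \cite{BK} constructed minimal analytic diffeomorphisms with any finite number of ergodic measures (see also \cite{Khu}). We obtain all simplices.

\begin{thm} \label{thm:b}
In the setting of Theorem~\ref{thm:a}, suppose that $R$ commutes with a smooth, transitive, volume-preserving action of a compact connected Lie group. Then $f$ can be chosen to be real-analytic. More precisely, $M$ can be embedded as an orbit of an orthogonal representation on some $\rr^D$, and $f$ can be chosen to be the restriction of a holomorphic automorphism of $\cc^D$. This applies to the tori $\torus^k$ and the spheres $\sphere^{2k-1}$ for $k\ge2$, and to all compact connected Lie groups of dimension at least two.
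\end{thm}

The additional ingredient is Theorem~\ref{thm:twists}, which approximates our transport maps by products of polynomial twists of the kind used in \cite{FK}. The idea of generating vector fields from twists by Lie brackets belongs to Anders\'en--Lempert theory \cite{AL}, and our use of bivectors is modelled on work of Kaliman and Kutzschebauch \cite{KK}. Approximation of this kind was brought into the Anosov--Katok method by Berger \cite{Ber}.

Goal~\ref{goal:cstar} concerns the simple projectionless $\cs$-algebras $C(\sphere^{2k-1})\rtimes_f\zz$ introduced by Connes \cite{Con}. They are known to be classified by their trace simplices \cite{Lin}. Theorem~\ref{thm:b} supplies the range of this invariant.

\begin{thm} \label{thm:c}
Let $k\ge2$. Taking trace simplices is a bijection from the isomorphism classes of crossed products $C(\sphere^{2k-1})\rtimes_f\zz$ by minimal homeomorphisms onto the affine homeomorphism classes of metrisable Choquet simplices. Each isomorphism class contains the crossed product by a volume-preserving real-analytic diffeomorphism.
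\end{thm}

\subsection*{Organisation}

Section~\ref{section:simplices} factors a simplex through the invariant measures of a circle action (Proposition~\ref{prop:factor}). Section~\ref{section:transport} proves the simultaneous transport theorem (Theorem~\ref{thm:transport}). These are combined in Section~\ref{section:generic} into a realisation theorem for any sufficiently large group of diffeomorphisms (Theorem~\ref{thm:generic}), which gives Theorem~\ref{thm:a}. Section~\ref{section:twists} constructs an analytic group of this kind and proves Theorem~\ref{thm:b}. Section~\ref{section:consequences} contains examples and the proof of Theorem~\ref{thm:c}.

\begin{notation}
The following conventions are in force throughout.
\begin{items}
\item $M$, $R=(R_t)_{t\in\torus}$, $\vol$, $\Delta$ and $z_0$ are as in Theorem~\ref{thm:a}, where $\torus=\rr/\zz$. Simplices are nonempty. We write $d=\dim M$, and $\zeta$ for the nowhere vanishing vector field that generates $R$. We fix a compatible metric $\rho_\Delta$ on $\Delta$, and an $R$-invariant Riemannian metric on $M$ with distance function $\rho$. The product $M\times M$ has the sum metric.
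\item $\prob(X)$ is the space of Borel probability measures on a compact metric space $X$. Its weak$^*$-topology is induced by the Wasserstein metric
\[
W_1(\mu,\nu)=\sup\left\{\left|\int F\,d\mu-\int F\,d\nu\right| \mid F\colon X\to\rr\text{ is $1$-Lipschitz}\right\}.
\]
This metric is jointly convex, so estimates in $W_1$ can be integrated, and it does not increase on passing to marginals. A measure is \emph{faithful} if it has full support. For maps $g,h\colon M\to M$, we write $(g,h)$ for $x\mapsto(g(x),h(x))$.
\item $\prob_R(M)$ is the set of $R$-invariant elements of $\prob(M)$. The \emph{orbit measure} of $x\in M$ is $m_x=\int_\torus\delta_{R_tx}\,dt$. It depends continuously on $x$, and
\[
\nu=\int_M m_x\,d\nu(x)\quad\text{for every }\nu\in\prob_R(M).
\]
A map defined on $M$ is \emph{$R$-invariant} if it is constant on orbits. Integrals of maps into compact convex sets are barycentres.
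\item $\Gamma_q\subseteq\torus$ is the subgroup of order $q$, acting on $M$ through $R$. We call $q$ \emph{admissible} if this action is free. Since $M$ is compact and $\zeta$ does not vanish, the isotropy groups of $R$ have bounded order, so all large primes are admissible.
\item For admissible $q$, we write $\cD_q$ for the group of diffeomorphisms of $M$ that are joined to the identity by a smooth isotopy commuting with $\Gamma_q$. Such isotopies are exactly the lifts of isotopies of the closed manifold $M/\Gamma_q$.
\end{items}
\end{notation}

\section{Simplices and orbit spaces} \label{section:simplices}

We use only one structural fact about Choquet simplices \cite[Theorem 5.2 and its corollary]{LL}.

\begin{theorem}[Lazar--Lindenstrauss] \label{thm:ll}
Every metrisable Choquet simplex is affinely homeomorphic to the inverse limit of a sequence of finite-dimensional simplices with surjective affine connecting maps.
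\end{theorem}

The next proposition is the counterpart of one step of the intertwining in \cite[Theorem 5.3]{Jac}. There, vertices are sent to point masses. Here, they are sent to mutually singular measures chosen so that $z_0$ goes to the volume.

\begin{proposition} \label{prop:factor}
For every $\delta>0$ there are a continuous affine map $\kappa\colon\Delta\to\prob_R(M)$ and a continuous $R$-invariant map $\lambda\colon M\to\Delta$ such that $\kappa(z_0)=\vol$, every $\kappa(z)$ is faithful, and
\[
\rho_\Delta\left(\int_M\lambda\,d\kappa(z),z\right)<\delta\quad\text{for every }z\in\Delta.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:ll}, there is a continuous affine surjection $\pi$ from $\Delta$ onto a standard simplex $\Sigma\subseteq\rr^k$, with vertices $e_1,\dots,e_k$, whose fibres have diameter less than $\delta/2$. Lifting the vertices gives an affine section $s\colon\Sigma\to\Delta$, and $\rho_\Delta(s(\pi(z)),z)<\delta/2$ for all $z$. Choose $\eta\in(0,1)$ such that $\|w-w'\|_1\le4\eta$ implies $\rho_\Delta(s(w),s(w'))<\delta/2$. Write $\pi(z_0)=(a_1,\dots,a_k)$.

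Let $B=M/\torus$ be the orbit space and identify $\prob_R(M)$ with $\prob(B)$. As $d\ge2$, the measure $\vol$ has no atoms in $B$. We can therefore partition $B$ into nonempty Borel sets $A_1,\dots,A_k$ with $\vol(A_i)=a_i$. Let $\nu_i$ be $a_i^{-1}\vol|_{A_i}$ if $a_i>0$, and a point mass in $A_i$ if $a_i=0$. Then $\nu_i(A_i)=1$ and $\sum_ia_i\nu_i=\vol$. Define
\[
\kappa(z)=(1-\eta)\sum_{i=1}^k\pi(z)_i\,\nu_i+\eta\,\vol.
\]
These measures are faithful, and $\kappa(z_0)=\vol$.

Choose compact sets $L_i\subseteq A_i$ with $\nu_i(L_i)>1-\eta$. They are disjoint, so Urysohn's lemma gives a continuous map $\ell\colon B\to\Sigma$ equal to $e_i$ on $L_i$. Then $\|\int\ell\,d\nu_i-e_i\|_1\le2\eta$ for each $i$, and hence $\|\int\ell\,d\kappa(z)-\pi(z)\|_1\le4\eta$ for each $z$. Put $\lambda=s\circ\ell$. The point $\int\lambda\,d\kappa(z)=s(\int\ell\,d\kappa(z))$ is within $\delta/2$ of $s(\pi(z))$, so it is within $\delta$ of $z$.
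\end{proof}

\section{Continuous transport of orbits} \label{section:transport}

In this section $q$ is a fixed admissible integer. Our aim is to describe the families $(h_*m_x)_{x\in M}$ that can be approximately produced by a volume-preserving $h\in\cD_q$.

\subsection{Correcting the volume}

By a \emph{smooth volume} we mean a measure with smooth positive density. Orientability plays no role. We use Moser's theorem \cite{Mos} in the following two forms.

\begin{theorem}[Moser] \label{thm:moser}
\leavevmode
\begin{enumerate}[(1)]
\item \label{it:moser1} Let $\mu$ and $\nu$ be smooth volumes on a connected manifold such that $\mu-\nu$ has compact support and total mass zero. Then the endpoint of some compactly supported isotopy carries $\mu$ to $\nu$.
\item \label{it:moser2} A volume-preserving element of $\cD_q$ is the time-one map of a smooth time-dependent vector field that is divergence-free and $\Gamma_q$-invariant.
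\end{enumerate}
\end{theorem}

To see \eqref{it:moser2}, recall that Moser's construction with gradient vector fields assigns to each smooth volume $\mu\in\prob(M)$ a diffeomorphism $S(\mu)$ carrying $\mu$ to $\vol$. It depends smoothly on parameters, satisfies $S(\vol)=\id$, and commutes with $\Gamma_q$ when $\mu$ is $\Gamma_q$-invariant. One replaces an equivariant isotopy $g_s$ by $S((g_s)_*\vol)\circ g_s$.

We need a version that controls displacement by the weak$^*$ distance, with no bounds on the densities. Statements of this type are familiar in the study of measure-preserving homeomorphisms (cf.\ \cite{Fat}), but we include a proof.

\begin{proposition} \label{prop:volume}
For every $\eps>0$ there is $\delta>0$ with the following property. If $\nu\in\prob(M)$ is a $\Gamma_q$-invariant smooth volume and $W_1(\nu,\vol)<\delta$, then there is $g\in\cD_q$ such that $g_*\nu=\vol$ and $\rho(g(x),x)<\eps$ for every $x\in M$.
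\end{proposition}

\begin{proof}
We work on $N=M/\Gamma_q$, using the same symbols for the induced measures. There is $C\in\nn$ such that, for every $r>0$, an $r$-separated subset of a ball of radius $4r$ in $N$ has at most $C$ points. Fix $r<\eps/(4C)$ so small that open balls of radius $2r$ in $N$ are evenly covered by balls of the same radius in $M$. Let $U_1,\dots,U_J$ be the open balls of radius $2r$ about the points of a maximal $r$-separated set. Each meets fewer than $C$ of the others. They can therefore be divided into $C$ families, each consisting of disjoint balls, and we number them one family after another.

Let $(\varphi_j)$ be a smooth partition of unity with $\varphi_j$ nonzero and compactly supported in $U_j$, and put $a_{ij}=\int\varphi_i\varphi_j\,d\vol$. The graph with edge weights $a_{ij}$ is connected, because $N$ is. Hence the range of its Laplacian consists of all vectors in $\rr^J$ with coordinate sum zero. Write $\nu=F\cdot\vol$. The numbers $c_j=\int\varphi_j(1-F)\,d\vol$ have sum zero, and $|c_j|$ is at most $W_1(\nu,\vol)$ times the Lipschitz constant of $\varphi_j$. So, for a suitable $\delta$ independent of $\nu$, there are $u_1,\dots,u_J\in[-\frac14,\frac14]$ with
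\[
\sum_ia_{ij}(u_j-u_i)=c_j\quad\text{for every }j.
\]
Define
\[
F_j=\varphi_j\Big(1-F-\sum_i(u_j-u_i)\varphi_i\Big).
\]
Then $F_j$ is compactly supported in $U_j$, has integral zero, and $\sum_jF_j=1-F$. Moreover, with $\psi_j=\varphi_1+\dots+\varphi_j\in[0,1]$,
\[
F+F_1+\dots+F_j\ge(1-\psi_j)F+\tfrac12\psi_j>0.
\]
Thus $\nu_j=(F+F_1+\dots+F_j)\cdot\vol$ is a smooth volume, with $\nu_0=\nu$ and $\nu_J=\vol$. By Theorem~\ref{thm:moser}\eqref{it:moser1}, an isotopy supported in $U_j$ carries $\nu_{j-1}$ to $\nu_j$. Let $g_j\in\cD_q$ be the endpoint of its lift and let $g=g_J\circ\dots\circ g_1$. Then $g_*\nu=\vol$. The maps belonging to one family have disjoint supports, and together they move each point of $M$ by less than $4r$. So $g$ moves each point by less than $4Cr<\eps$.
\end{proof}

\subsection{Thin tubes}

A set of small volume may contain entire orbits, so the sets on which we give up control have to be small for every orbit measure.

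\begin{definition}
An open set $O\subseteq M$ is \emph{full} if it is $\Gamma_q$-invariant and $m_x(O)=1$ for every $x\in M$.
\end{definition}

\begin{lemma} \label{lemma:inner}
If $O$ is full and $\eps>0$, then there is a $\Gamma_q$-invariant compact set $K\subseteq O$ such that $m_x(K)>1-\eps$ for every $x\in M$.
\end{lemma}

\begin{proof}
Let $O_n$ be the set of points at distance greater than $1/n$ from $M\setminus O$. The sets $\{x\mid m_x(O_n)>1-\eps\}$ are open, increase with $n$ and cover $M$. So one of them equals $M$, and we take $K=\overline{O_n}$.
\end{proof}

A \emph{flow box} is a chart with range $(-a,a)^d$, $a\le1$, in which $\zeta$ is the first coordinate vector field. A \emph{flow ball} is an open Euclidean ball whose closure lies in a flow box.

\begin{lemma} \label{lemma:cells}
For every $r>0$ there are flow balls $V_1,\dots,V_J$ of diameter less than $r$, points $y_j\in V_j$ and a number $b$ such that:
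\begin{enumerate}[(1)]
\item \label{it:cell1} for each $j$, the sets $\gamma\overline{V_j}$, $\gamma\in\Gamma_q$, are pairwise disjoint;
\item \label{it:cell2} $y_j\notin\Gamma_q\overline{V_i}$ whenever $i\ne j$;
\item \label{it:cell3} for each $x\in M$, there are at most $b$ times $s\in\torus$ with $R_sx\in\bigcup_j\Gamma_q\partial V_j$;
\item \label{it:cell4} with $P_j=V_j\setminus\bigcup_{i<j}\Gamma_q\overline{V_i}$, the open sets $\gamma P_j$ are pairwise disjoint and cover the complement of $\bigcup_j\Gamma_q\partial V_j$. In particular, their union is full.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M$ by finitely many flow balls that have diameter less than $r$ and satisfy \eqref{it:cell1}. Pass to a subfamily that is minimal subject to $M=\bigcup_j\Gamma_q\overline{V_j}$. The complement of $\bigcup_{i\ne j}\Gamma_q\overline{V_i}$ is then a nonempty invariant open subset of $\Gamma_q\overline{V_j}$. So it meets $V_j$, which gives \eqref{it:cell2}. Each passage of $s\mapsto R_sx$ through a flow box $(-a,a)^d$ takes time $2a$ and meets a given sphere at most twice. This gives \eqref{it:cell3}. The disjointness in \eqref{it:cell4} is clear. A point outside all of the boundaries lies in $\Gamma_qP_j$, where $j$ is the least index for which it lies in $\Gamma_q\overline{V_j}$.
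\end{proof}

We can now imitate any equivariant continuous map on a full set by a diffeomorphism. We shrink each cell $P_j$ almost to a point, and then move these points along thin tubes as in \cite[Theorem 6.4]{Jac}.

\begin{proposition} \label{prop:tubes}
Let $O$ be full, let $c\colon O\to M$ be continuous and $\Gamma_q$-equivariant, and let $\eps>0$. Then there is $g\in\cD_q$ such that
\[
m_x(\{y\in O\mid\rho(g(y),c(y))<\eps\})>1-\eps\quad\text{for every }x\in M.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lemma:inner} to $O$ and $\eps/2$ to get a compact set $K'$. Choose $r>0$ such that points of $K'$ at distance less than $r$ have $c$-images at distance less than $\eps/3$. Take $V_j$, $y_j$ and $P_j$ from Lemma~\ref{lemma:cells} for this $r$. Apply Lemma~\ref{lemma:inner} to $\bigcup_j\Gamma_qP_j$ and $\eps/2$ to get $K''$, and put $K=K'\cap K''$. Then $m_x(K)>1-\eps$ for all $x$. The sets $K_j=K\cap P_j$ are compact, and $K=\bigcup_j\Gamma_qK_j$.

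Choose points $w_j\in M$ such that $c(K_j)$ lies in the open ball of radius $\eps/2$ about $w_j$. There is a nonempty open set of choices for each $w_j$. So we may assume that $y_1,\dots,y_J,w_1,\dots,w_J$ lie in distinct $\Gamma_q$-orbits. Since $d\ge2$, we can join $y_j$ to $w_j$ by a smooth path that avoids the $\Gamma_q$-orbits of the other $2J-2$ points. Project this path to $M/\Gamma_q$, and drag its initial point along it by an isotopy supported in a thin neighbourhood of the path. The lifted isotopy takes $y_j$ to $w_j$ and fixes the other $2J-2$ points. Composing over $j$, we get $g_0\in\cD_q$ with $g_0(y_j)=w_j$ for every $j$.

Choose a neighbourhood $B_j\subseteq V_j$ of $y_j$ that misses $\Gamma_q\overline{V_i}$ for all $i\ne j$, and that $g_0$ maps into the open ball of radius $\eps/2$ about $w_j$. As $V_j$ is a ball, a compactly supported isotopy of $V_j$ pushes $K_j$ into $B_j$. Copying it to the translates of $V_j$ gives $g_j\in\cD_q$, supported in $\Gamma_qV_j$, with $g_j(K_j)\subseteq B_j$. Put
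\[
g=g_0\circ g_J\circ\dots\circ g_1.
\]
Let $y\in K_j$. The maps $g_1,\dots,g_{j-1}$ fix $y$, by the definition of $P_j$. The map $g_j$ sends $y$ into $B_j$, which is fixed pointwise by $g_{j+1},\dots,g_J$. Hence $\rho(g(y),w_j)<\eps/2$ and $\rho(g(y),c(y))<\eps$. By equivariance, the last inequality holds on all of $K$.
\end{proof}

\subsection{Prescribing the statistics of orbits}

Let us call a map $\Phi\colon M\to\prob_R(M)$ a \emph{kernel} if it is continuous and $R$-invariant. We will distribute the orbit of $x$ according to $\Phi(x)$. To obtain weak mixing later, we also make the positions at times $s$ and $s+t$ nearly independent, for one fixed $t$.

\begin{lemma} \label{lemma:colouring}
For every kernel $\Phi$ and $\eps>0$, there are $t\in\torus$, a full set $O$ and a continuous $\Gamma_q$-equivariant map $c\colon O\to M$ such that
\[
\sup_{x\in M}W_1\big((c,c\circ R_t)_*m_x,\Phi(x)\times\Phi(x)\big)<\eps.
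\]
\end{lemma}

\begin{proof}
Let $(\varphi_i)$ be a finite partition of unity subordinate to small balls with centres $p_i$. Then $\Phi(x)$ is uniformly close to the average over $\Gamma_q$ of $\sum_i(\int\varphi_i\,d\Phi(x))\delta_{p_i}$. After relabelling, it therefore suffices to prove the estimate with $\Phi(x)$ replaced by $\Gamma_q$-invariant probability measures of the form
\[
\Psi(x)=\sum_{i=1}^k\lambda_i(x)\delta_{p_i},
\]
where the functions $\lambda_i\ge0$ are continuous and $R$-invariant. Put $\Lambda_0=0$ and $\Lambda_i=\lambda_1+\dots+\lambda_i$.

Take a family as in Lemma~\ref{lemma:cells}, for any $r$, and let $\theta_j\colon V_j\to(-1,1)$ be the first flow box coordinate. Let $L>0$ be a parameter. For $y\in P_j$ and $\gamma\in\Gamma_q$, set
\[
c(\gamma y)=\gamma p_i\quad\text{if}\quad L\theta_j(y)^2\in(\Lambda_{i-1}(y),\Lambda_i(y))+\zz.
\]
This defines a locally constant equivariant map on a $\Gamma_q$-invariant open set $O$. Along an orbit, the functions $\Lambda_i$ are constant and $\theta_j$ increases at unit speed. So each orbit has only finitely many points outside $O$, and $O$ is full.

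Fix a small $t>0$. For $(n,n')\in\zz^2\setminus\{0\}$, the polynomial $n\theta^2+n'(\theta+t)^2$ is not constant. By van der Corput's lemma,
\[
\int_I\exp\big(2\pi iL(n\theta^2+n'(\theta+t)^2)\big)\,d\theta\to0\quad\text{as }L\to\infty,
\]
uniformly over intervals $I\subseteq[-1,1]$. Now sandwich the indicator functions of the rectangles of a fine finite grid in $\torus^2$ between trigonometric polynomials, as in the proof of Weyl's criterion. We obtain
\begin{equation} \label{eqn:weyl}
\big|\{\theta\in I\mid L\theta^2\in A,\ L(\theta+t)^2\in A'\}\big|-|I|\,|A|\,|A'|\to0,
\end{equation}
uniformly over such $I$ and over arcs $A,A'\subseteq\torus$. Here $|\cdot|$ is Lebesgue measure.

Let $x\in M$. For each time $s_0$ counted in Lemma~\ref{lemma:cells}\eqref{it:cell3}, delete the arc $[s_0-t,s_0]$ from $\torus$. There is at least one such time, since a flow ball contains no whole orbit. We have deleted measure at most $bt$, and at most $b$ arcs remain. On each remaining arc $I$, the points $R_sx$ and $R_{s+t}x$ stay in one set $\gamma P_j$. Their coordinates $\theta_j\circ\gamma^{-1}$ are $\theta$ and $\theta+t$, where $\theta$ runs at unit speed through an interval of length $|I|$. By \eqref{eqn:weyl}, the image of Lebesgue measure on $I$ under $s\mapsto(c(R_sx),c(R_{s+t}x))$ differs from
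\[
|I|\sum_{i,i'}\lambda_i(x)\lambda_{i'}(x)\,\delta_{(\gamma p_i,\gamma p_{i'})}=|I|\cdot\Psi(x)\times\Psi(x)
\]
by $o(1)$ in total variation norm as $L\to\infty$, uniformly in $x$ and $I$. Summing over the arcs gives
\[
\sup_{x\in M}\big\|(c,c\circ R_t)_*m_x-\Psi(x)\times\Psi(x)\big\|\le2bt+o(1).
\]
The metric $W_1$ is bounded by a constant multiple of this norm. It remains to choose first $t$ small and then $L$ large.
\end{proof}

If $h$ preserves volume, then the average of the measures $h_*m_x$ is $\vol$. The next theorem shows that, up to approximation, this is the only constraint on a kernel.

\begin{theorem} \label{thm:transport}
For every admissible $q$ and $\eps>0$ there is $\delta>0$ with the following property. If $\Phi$ is a kernel with $W_1(\int_M\Phi\,d\vol,\vol)<\delta$, then there are a volume-preserving $h\in\cD_q$ and $t\in\torus$ such that
\[
\sup_{x\in M}W_1\big((h,h\circ R_t)_*m_x,\Phi(x)\times\Phi(x)\big)<\eps.
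\]
\end{theorem}

\begin{proof}
Let $\delta_0$ be given by Proposition~\ref{prop:volume} for $\eps/4$, and put $\delta=\frac12\min\{\delta_0,\eps\}$. Take $c$ and $t$ from Lemma~\ref{lemma:colouring} with tolerance $\delta/2$. Apply Proposition~\ref{prop:tubes} to $c$ with tolerance $\eta$ to get $g\in\cD_q$. For every $x$, the maps $(g,g\circ R_t)$ and $(c,c\circ R_t)$ are within $2\eta$ of each other outside a set of $m_x$-measure at most $2\eta$. So, for small $\eta$,
\[
\sup_{x\in M}W_1\big((g,g\circ R_t)_*m_x,\Phi(x)\times\Phi(x)\big)<\delta.
\]
Taking first marginals and integrating against $\vol$ gives $W_1(g_*\vol,\int\Phi\,d\vol)<\delta$. Hence $W_1(g_*\vol,\vol)<\delta_0$. By Proposition~\ref{prop:volume}, there is $g'\in\cD_q$ that moves points by less than $\eps/4$ and is such that $h=g'\circ g$ preserves volume. Replacing $g$ by $h$ increases the displayed supremum by at most $\eps/2$.
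\end{proof}

\section{Generic realisations} \label{section:generic}

We treat the smooth and analytic cases together by isolating what is required of the group of conjugacies.

\begin{definition} \label{def:rich}
Let $\cG$ be a completely metrisable topological group acting continuously on $M$ by volume-preserving diffeomorphisms. Suppose that $R$ is induced by a continuous homomorphism $\torus\to\cG$, also written $t\mapsto R_t$. We call $\cG$ \emph{rich} if, for every admissible $q$, every volume-preserving element of $\cD_q$ is a uniform limit on $M$ of elements of $\cG$ that commute in $\cG$ with $R_{1/q}$.
\end{definition}

\begin{example} \label{ex:smooth}
The group of all volume-preserving $C^\infty$ diffeomorphisms of $M$, with the $C^\infty$ topology, is Polish and is trivially rich.
\end{example}

Fix a rich group $\cG$. Let $\cS$ be the set of continuous affine maps $\sigma\colon\Delta\to\prob_R(M)$ with $\sigma(z_0)=\vol$. It contains a constant map, so it is nonempty. Give $C(\Delta,\prob(M))$ the uniform metric associated with $W_1$, and let $\cX$ be the closure in $\cG\times C(\Delta,\prob(M))$ of the set of pairs
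\begin{equation} \label{eqn:pairs}
(HR_\alpha H^{-1},H_*\circ\sigma),\qquad H\in\cG,\ \alpha\in\torus,\ \sigma\in\cS.
\end{equation}
Then $\cX$ is nonempty and completely metrisable. Passing to limits, we see that for every $(f,\iota)\in\cX$ the map $\iota$ is affine, sends $z_0$ to $\vol$ and takes values in $\prob_f(M)$.

\begin{theorem} \label{thm:generic}
For all $(f,\iota)$ in a dense $G_\delta$ subset of $\cX$, the map $\iota$ is an affine homeomorphism from $\Delta$ onto $\prob_f(M)$, the diffeomorphism $f$ is minimal, and every ergodic invariant measure of $f$ is weakly mixing.
\end{theorem}

\begin{proof}
For $\iota\in C(\Delta,\prob(M))$, consider the compact set
\[
\cQ(\iota)=\left\{\int_\Delta\iota(z)\times\iota(z)\,dP(z)\mid P\in\prob(\Delta)\right\}\subseteq\prob(M\times M).
\]
The Hausdorff distance between $\cQ(\iota)$ and $\cQ(\iota')$ is at most twice the uniform distance between $\iota$ and $\iota'$. For $\eps>0$, let $\cU_\eps$ be the set of $(f,\iota)\in\cX$ such that:
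\begin{enumerate}[(a)]
\item \label{it:a} $\iota(z)\ne\iota(z')$ whenever $\rho_\Delta(z,z')\ge\eps$;
\item \label{it:b} $\int\max\{\eps-\rho(x,\cdot),0\}\,d\iota(z)>0$ for all $x\in M$ and $z\in\Delta$;
\item \label{it:c} $\dist(\mu,\iota(\Delta))<\eps$ for every $\mu\in\prob_f(M)$;
\item \label{it:d} there is $n\ge1$ such that $\dist((\id,f^n)_*\iota(z),\cQ(\iota))<\eps$ for every $z\in\Delta$.
\end{enumerate}

\emph{Step 1: $\cU_\eps$ is open.} Conditions \eqref{it:a} and \eqref{it:b}, and condition \eqref{it:d} for fixed $n$, are strict inequalities between jointly continuous functions, required on compact sets of parameters. So they are open. Suppose that $(f_j,\iota_j)\to(f,\iota)$ and that $\mu_j\in\prob_{f_j}(M)$ satisfies $\dist(\mu_j,\iota_j(\Delta))\ge\eps$. Since $f_j\to f$ uniformly on $M$, any limit point $\mu$ of $(\mu_j)$ is $f$-invariant, and $\dist(\mu,\iota(\Delta))\ge\eps$. So \eqref{it:c} is open as well.

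\emph{Step 2: $\cU_\eps$ is dense.} It suffices to approximate a pair $(f,\iota)$ of the form \eqref{eqn:pairs} in which $\alpha=p/q$ with $q$ admissible. Let $0<\eta<\eps/3$. The maps $H_*$ and $(H\times H)_*$ are uniformly continuous. Choose $\eta'>0$ so that they send measures at distance less than $2\eta'$ to measures at distance less than $\eta$. Let $\delta$ be given by Theorem~\ref{thm:transport} for $q$ and $\eta'$. By Proposition~\ref{prop:factor} and the uniform continuity of $\sigma$, there are $\kappa\in\cS$ with faithful values and a continuous $R$-invariant map $\lambda\colon M\to\Delta$ such that $\tilde z=\int\lambda\,d\kappa(z)$ satisfies
\begin{equation} \label{eqn:factor}
\rho_\Delta(\tilde z,z)<\frac\eps2\quad\text{and}\quad W_1(\sigma(\tilde z),\sigma(z))<\min\{\delta,\eta'\}
\end{equation}
for every $z\in\Delta$.

The map $\Phi=\sigma\circ\lambda$ is a kernel. Since $\kappa(z_0)=\vol$, its average is $\int\Phi\,d\vol=\sigma(\tilde z_0)$, which is within $\delta$ of $\sigma(z_0)=\vol$. Theorem~\ref{thm:transport} therefore gives $h$ and $t$ with
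\begin{equation} \label{eqn:transported}
\sup_{x\in M}W_1\big((h,h\circ R_t)_*m_x,\Phi(x)\times\Phi(x)\big)<\eta'.
\end{equation}
This inequality survives uniformly small changes of $h$ and small changes of $t$. By richness, we may assume that $h\in\cG$ and that $h$ commutes with $R_\alpha$. For irrational $\beta$, put
\[
f'=(Hh)R_\beta(Hh)^{-1}\quad\text{and}\quad\iota'=(Hh)_*\circ\kappa.
\]
Then $(f',\iota')\in\cX$. As $\beta\to\alpha$, we have $f'\to HhR_\alpha h^{-1}H^{-1}=f$ in $\cG$.

Take first marginals in \eqref{eqn:transported} and integrate against $\nu\in\prob_R(M)$. This gives
\begin{equation} \label{eqn:marginal}
W_1\left(h_*\nu,\sigma\Big(\int\lambda\,d\nu\Big)\right)<\eta'.
\end{equation}
For $\nu=\kappa(z)$, \eqref{eqn:factor} and \eqref{eqn:marginal} give $W_1(h_*\kappa(z),\sigma(z))<2\eta'$. Hence
\begin{equation} \label{eqn:close}
W_1(\iota'(z),\iota(z))<\eta\quad\text{for every }z\in\Delta.
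\end{equation}
As $\eta$ can be arbitrarily small, it remains to show that $(f',\iota')\in\cU_\eps$ for every irrational $\beta$.

If $\iota'(z_1)=\iota'(z_2)$, then $\kappa(z_1)=\kappa(z_2)$. So $\tilde z_1=\tilde z_2$, and $\rho_\Delta(z_1,z_2)<\eps$ by \eqref{eqn:factor}. This is \eqref{it:a}. Condition \eqref{it:b} holds because each $\iota'(z)$ is faithful. Since $\beta$ generates a dense subgroup of $\torus$, we have $\prob_{f'}(M)=(Hh)_*\prob_R(M)$. By \eqref{eqn:marginal}, each of these measures is within $\eta$ of $\iota(\Delta)$, and so by \eqref{eqn:close} it is within $2\eta$ of $\iota'(\Delta)$. This is \eqref{it:c}. Finally, choose $n\ge1$ with $n\beta$ so close to $t$ that \eqref{eqn:transported} holds with $n\beta$ in place of $t$. Integrating against $\kappa(z)$ and applying $(H\times H)_*$, we see that
\[
(\id,(f')^n)_*\iota'(z)=(H\times H)_*(h,h\circ R_{n\beta})_*\kappa(z)
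\]
is within $\eta$ of
\[
\int_M\iota(\lambda(x))\times\iota(\lambda(x))\,d\kappa(z)(x)\in\cQ(\iota).
\]
By \eqref{eqn:close}, it is within $3\eta<\eps$ of $\cQ(\iota')$. This is \eqref{it:d}.

\emph{Step 3: conclusion.} By Baire's theorem, $\bigcap_{j\ge1}\cU_{1/j}$ is a dense $G_\delta$ subset of $\cX$. Let $(f,\iota)$ belong to it. By \eqref{it:a}, $\iota$ is injective. By \eqref{it:c}, its compact range is all of $\prob_f(M)$. So $\iota$ is an affine homeomorphism onto $\prob_f(M)$. By \eqref{it:b}, every invariant measure of $f$ is faithful. Every nonempty closed invariant set supports an invariant measure, so $f$ is minimal.

Let $n_j$ witness \eqref{it:d} for $\eps=1/j$, and let $\mu=\iota(z)$ be ergodic, so that $z$ is an extreme point of $\Delta$. Any limit point of $(\id,f^{n_j})_*\mu$ has the form $\int\iota(w)\times\iota(w)\,dP(w)$ and has first marginal $\mu$. So $P$ has barycentre $z$, which forces $P=\delta_z$. Thus $(\id,f^{n_j})_*\mu\to\mu\times\mu$. By density of $C(M)$ in $L^2(\mu)$, it follows that $\langle F\circ f^{n_j},F\rangle\to0$ for every $F\in L^2(\mu)$ of mean zero. If $F$ is an eigenfunction, these inner products have modulus $\|F\|_2^2$, so $F=0$. Hence $\mu$ is weakly mixing.
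\end{proof}

Theorem~\ref{thm:a} follows from Theorem~\ref{thm:generic} and Example~\ref{ex:smooth}.

\section{Analytic twists} \label{section:twists}

We now assume that $R$ commutes with a transitive volume-preserving action of a compact connected Lie group $G$. Replacing $G$ by $G\times\torus$, we may assume that $R$ is the action of a central circle in $G$. Elements of the Lie algebra $\fg$ will be identified with the vector fields that they induce, so $\zeta$ is central in $\fg$. We take the Riemannian metric to be $G$-invariant. Its volume is then a multiple of $\vol$.

By Mostow's embedding theorem \cite{Mow}, we can regard $M$ as an orbit of an orthogonal representation of $G$ on some $\rr^D$. In particular, $M$ is a real-analytic submanifold. Let $\cG^\omega$ be the group of holomorphic automorphisms of $\cc^D$ that map $M$ onto itself and preserve $\vol$. Give it the topology of locally uniform convergence of maps and their inverses. It is a closed subgroup of the Polish group of homeomorphisms of $\cc^D$, and it contains the linear maps induced by $G$.

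Call $\xi\in\fg$ \emph{periodic} if $\exp(s\xi)=1$ for some $s>0$. The periodic elements span $\fg$, because they span the Lie algebra of each maximal torus.

\begin{definition}
Let $q$ be admissible. A \emph{$q$-twist} is a map of the form
\[
\cc^D\to\cc^D,\qquad v\mapsto\exp(\psi(v)\xi)v,
\]
where $\xi\in\fg$ is periodic and $\psi$ is a polynomial with real coefficients that is invariant under $\Gamma_q$ and $\exp(\rr\xi)$.
\end{definition}

By analytic continuation, $\psi$ is invariant under $\exp(\cc\xi)$. So a $q$-twist is a holomorphic automorphism, whose inverse is obtained by changing the sign of $\psi$. It commutes with $R_{1/q}$. On $M$ it is the time-one map of the vector field $\psi\xi$, whose divergence is $\xi\psi=0$. Thus $q$-twists belong to $\cG^\omega$.

\begin{theorem} \label{thm:twists}
For every admissible $q$, every volume-preserving element of $\cD_q$ is a uniform limit on $M$ of finite products of $q$-twists. In particular, $\cG^\omega$ is rich.
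\end{theorem}

\begin{proof}
Let $\cE$ be the closure, in the homeomorphism group of $M$, of the group generated by the $q$-twists. Put $N=M/\Gamma_q$, and identify functions and vector fields on $N$ with $\Gamma_q$-invariant ones on $M$. Let $\fL$ be the set of smooth divergence-free vector fields on $N$ whose flows on $M$ lie in $\cE$. By the product formulae for the flows of a sum and of a bracket, $\fL$ is a Lie algebra. By Gr\"onwall's inequality, it is closed under uniform limits within the smooth divergence-free fields. Since $\cE$ is a group, $\fL$ is also invariant under pushforward by the flows of its own elements.

We will show that $\fL$ contains every smooth divergence-free field on $N$. This suffices, by Theorem~\ref{thm:moser}\eqref{it:moser2}, because the time-one map of a time-dependent field is a uniform limit of products of flows of its values at fixed times.

\emph{Step 1: brackets of twists.} Let $\xi$ be periodic and let $a\in C^\infty(N)$ satisfy $\xi a=0$. Approximate $a$ uniformly on $M$ by real polynomials, and average these over the compact group $\Gamma_q\exp(\rr\xi)$. This shows that $a\xi\in\fL$. In particular, $\fg\subseteq\fL$.

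For a smooth bivector field $\beta$ on $N$, let $\partial\beta$ be the vector field determined by
\[
\int_N\theta(\partial\beta)\,d\vol=-\int_Nd\theta(\beta)\,d\vol\quad\text{for every $1$-form }\theta.
\]
It is divergence-free, and $\partial$ commutes with volume-preserving diffeomorphisms. Since $\xi$ and $\zeta$ commute and preserve volume, integration by parts gives
\begin{equation} \label{eqn:partial}
\partial(F\,\xi\wedge\zeta)=(\xi F)\zeta-(\zeta F)\xi\quad\text{for }F\in C^\infty(N).
\end{equation}
If $\xi a=0$ and $\zeta b=0$, it follows that
\begin{equation} \label{eqn:bracket}
\partial(ab\,\xi\wedge\zeta)=a(\xi b)\zeta-b(\zeta a)\xi=[a\xi,b\zeta]\in\fL.
\end{equation}

\emph{Step 2: localisation.} Fix $x\in N$. Call a periodic $\xi$ \emph{adapted} to $x$ if $\xi(x)\notin\rr\zeta(x)$ and the $\xi$-orbit and the $\zeta$-orbit of $x$ meet only at $x$. Let $\xi_0$ be any periodic element with $\xi_0(x)\notin\rr\zeta(x)$. Then $\xi_0$ and $\zeta$ generate a two-torus $T\subseteq G$, whose stabiliser $T_x$ is finite. In the two-torus $T/T_x$, the circle generated by $\zeta$ has a complementary circle subgroup. This circle is generated by some $\xi\in\xi_0+\rr\zeta$, which is periodic and adapted to $x$. By transitivity, therefore,
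\begin{equation} \label{eqn:span}
T_xN\text{ is spanned by $\zeta(x)$ and the vectors $\xi(x)$ with $\xi$ adapted to $x$.}
\end{equation}

Let $\xi$ be adapted to $x$. We claim that $x$ has a neighbourhood $U$ such that
\begin{equation} \label{eqn:local}
\partial(F\,\xi\wedge\zeta)\in\fL\quad\text{for every }F\in C_c^\infty(U).
\end{equation}
Since $R$ is central in a transitive group, all points of $N$ have the same isotropy group in $\torus$. So $N\to N/\torus$ is a submersion onto a closed manifold. Choose $\zeta$-invariant smooth functions $b_1,\dots,b_l$ that embed $N/\torus$ in $\rr^l$. The $\xi$-orbit $S$ of $x$ is an embedded circle to which $\zeta$ is nowhere tangent. Choose a smooth function $a_1$ with $\zeta a_1=1$ on $S$, and a smooth function $a_2\ge0$ with zero set $S$. Averaging over the flow of $\xi$ preserves these properties, so we may assume that $\xi a_1=\xi a_2=0$.

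The map $u=(a_1,a_2,b_1,\dots,b_l)\colon N\to\rr^{l+2}$ is an immersion at $x$, and $u^{-1}(u(x))=\{x\}$. By compactness of $N$, there is an open neighbourhood $\Omega$ of $u(x)$ such that $u$ embeds $U=u^{-1}(\Omega)$ as a closed submanifold of $\Omega$. Every $F\in C_c^\infty(U)$ is then of the form $P\circ u$ with $P\in C_c^\infty(\Omega)$. So $F$ is a $C^1$-limit of polynomials in the coordinates of $u$. Each monomial in these coordinates is a product $ab$ with $\xi a=0$ and $\zeta b=0$. Now \eqref{eqn:local} follows from \eqref{eqn:partial} and \eqref{eqn:bracket}.

\emph{Step 3: all bivectors.} Let $\mathcal B$ be the $C^\infty(N)$-module of bivector fields $\beta$ such that $\partial(F\beta)\in\fL$ for every $F\in C^\infty(N)$. It is invariant under the flows of elements of $\fL$. Consider the linear subspaces
\[
E_x=\{\beta(x)\mid\beta\in\mathcal B\}\subseteq\Lambda^2T_xN\quad\text{and}\quad V_x=\{v\in T_xN\mid v\wedge T_xN\subseteq E_x\}.
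\]
By \eqref{eqn:local}, $\xi(x)\wedge\zeta(x)\in E_x$ whenever $\xi$ is adapted to $x$. So $\zeta(x)\in V_x$, by \eqref{eqn:span}.

Given an adapted $\xi$, choose $F$ as in \eqref{eqn:local} with $dF(x)=0$ and $(\zeta\zeta F)(x)=1$. The field $Y=(\xi F)\zeta-(\zeta F)\xi$ lies in $\fL$ and vanishes at $x$. Its flow fixes $x$ and has derivative $e^{sA}$ there, where $A$ is the linearisation of $Y$ at $x$. Since the flow preserves $\mathcal B$, the subspace $V_x$ is invariant under every $e^{sA}$, and hence under $A$. Thus $V_x$ contains
\[
A\zeta(x)=[\zeta,Y](x)=(\zeta\xi F)(x)\,\zeta(x)-\xi(x),
\]
and so it contains $\xi(x)$. By \eqref{eqn:span}, $V_x=T_xN$, that is, $E_x=\Lambda^2T_xN$. Consequently $\mathcal B$ contains a local frame near every point. A partition of unity shows that it contains every smooth bivector field. In other words, the range of $\partial$ lies in $\fL$.

\emph{Step 4: the harmonic part.} Use the metric to identify vector and bivector fields with forms. Then $\partial$ is minus the codifferential, and divergence-free fields are coclosed $1$-forms. By the Hodge theorem, each of them is the orthogonal sum of an element of the range of $\partial$ and a harmonic form. Since $\fg\subseteq\fL$, it remains to show that orthogonal projection maps $\fg$ onto the finite-dimensional space of harmonic $1$-forms.

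Let $\theta$ be harmonic and orthogonal to $\fg$. As $G$ is connected and acts by isometries, $\theta$ is $G$-invariant. For $\xi\in\fg$, Cartan's formula gives $d(\theta(\xi))=0$. So $\theta(\xi)$ is constant, and it is zero by orthogonality. Transitivity now gives $\theta=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
Apply Theorem~\ref{thm:generic} to the rich group $\cG^\omega$. For a compact connected Lie group, and in particular for a torus, let $G$ be the group of left translations and let $R$ be right translation by a circle subgroup. For $\sphere^{2k-1}\subseteq\cc^k$, let $G=U(k)$ and let $R$ be multiplication by scalars.
\end{proof}

\begin{remark}
The density in Theorem~\ref{thm:generic} gives a little more. In Theorems~\ref{thm:a} and~\ref{thm:b}, we can take $f$ arbitrarily close to any given $R_\alpha$, in the $C^\infty$ topology and in $\cG^\omega$ respectively. At the same time, we can take $\iota$ arbitrarily close to any given element of $\cS$. Homogeneity is used only in this section, and we make no claim of analyticity without it.
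\end{remark}

\section{Ergodic boundaries and crossed products} \label{section:consequences}

The freedom to choose $z_0$ allows us to prescribe the ergodic decomposition of the volume.

\begin{corollary} \label{cor:polish}
Let $M$ be as in Theorem~\ref{thm:b}, let $E$ be a Polish space and let $E_0\subseteq E$ be nonempty and at most countable. Then $M$ has a minimal, volume-preserving, real-analytic diffeomorphism whose space of ergodic measures is homeomorphic to $E$, in such a way that $E_0$ corresponds to the absolutely continuous ones.
\end{corollary}

\begin{proof}
Every nonempty Polish space is homeomorphic to the extreme boundary of a metrisable Choquet simplex \cite{Hay}. So we may assume that $E=\partial_e\Delta$. Apply Theorem~\ref{thm:b} with $z_0=\sum_{e\in E_0}a_ee$, where the weights $a_e$ are strictly positive and have sum one. Then $\vol=\sum_{e\in E_0}a_e\iota(e)$, so $\iota(e)$ is absolutely continuous for $e\in E_0$. Any other ergodic measure is singular with respect to each of these, and hence with respect to $\vol$.
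\end{proof}

\begin{example}
Let $\Delta$ be the Poulsen simplex, whose extreme points are dense, and let $z_0$ be extreme. We obtain a minimal analytic diffeomorphism of $\torus^2$ for which area is weakly mixing, and for which the weakly mixing measures are dense in an infinite-dimensional simplex of invariant measures. If instead $\Delta$ is a segment and $z_0$ is an endpoint, there are exactly two ergodic measures, namely area and a singular measure.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:c}]
Let $f$ be a minimal homeomorphism of $\sphere^{2k-1}$ and put $A_f=C(\sphere^{2k-1})\rtimes_f\zz$. Since $f$ has no periodic points, restriction of traces is an affine homeomorphism $T(A_f)\cong\prob_f(\sphere^{2k-1})$. By Theorem~\ref{thm:b}, every metrisable Choquet simplex therefore occurs as $T(A_f)$ for some real-analytic, volume-preserving $f$.

It remains to see that $T(A_f)$ determines $A_f$. This is known \cite{Lin}, and we recall the reason. The algebra $A_f$ is unital, simple, separable and nuclear and satisfies the universal coefficient theorem. It is $\mathcal Z$-stable because the sphere is finite-dimensional \cite{TW}. Such algebras are classified by $K_0$ with the class of the unit, $K_1$, the trace simplex, and the pairing of traces with $K_0$ \cite{CGSTW}. As $f$ has no fixed point, it has degree one. The Pimsner--Voiculescu sequence then gives $K_1(A_f)\cong\zz^2$, and shows that $K_0(A_f)$ is free abelian on $[1]$ and one further generator $e$. Since the sphere is connected and has trivial first cohomology, every trace takes integer values on $K_0(A_f)$ \cite{Exe}. The affine function $\tau\mapsto\tau(e)$ is therefore constant. Subtracting a multiple of $[1]$ from $e$, we may assume that it is zero. The whole invariant is thus determined by $T(A_f)$.
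\end{proof}

\end{document}
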